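\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\mathbf{f}}

\begin{document}
\title{Isometric embedding of nonpositively curved discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every compact subset of a complete, simply connected surface of nonpositive curvature has a smooth isometric embedding in $\R^3$, provided the metric lies in some Gevrey class. The curvature may vanish on any closed set and to infinite order. We also obtain local isometric embeddings of all Gevrey metrics of nonpositive curvature.
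\end{abstract}
\maketitle

\section{Introduction}

To realize a two-dimensional Riemannian metric by a smooth surface in $\R^3$, one has to solve the Gauss--Codazzi equations. These are hyperbolic where the Gauss curvature $K$ is negative, and they degenerate where $K=0$. For this reason, existence theorems for non-analytic metrics with $K\le0$ have restricted the way in which $K$ vanishes. We replace all such restrictions by a regularity condition.

\begin{definition}
Let $s>1$. A smooth function $f$ belongs to the \textbf{Gevrey class} $G^s$ if on each compact set there is a constant $C$ such that all derivatives of order $j$ are bounded by $C^{j+1}j!^s$, for every $j$. A Riemannian surface is of class $G^s$ if it has an atlas whose transition maps and metric coefficients are in $G^s$.
\end{definition}

Poznyak~\cite{Poznyak} proved that every geodesic disc in a complete, simply connected surface with $K<0$ can be isometrically immersed in $\R^3$. Our main result allows $K\le0$ and produces a surface without self-intersections.

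\begin{theorem}\label{main}
Let $1<s<\infty$, and let $(\Sigma,g)$ be a surface of class $G^s$ with $K\le0$.
\begin{enumerate}
\item[(a)] Every point of $\Sigma$ has a neighborhood with an isometric embedding in $\R^3$ of class $G^s$.
\item[(b)] If $\Sigma$ is complete and simply connected, then every compact subset of $\Sigma$ has such a neighborhood.
\end{enumerate}
\end{theorem}

\begin{remark}
Every closed subset of $\R^2$ is the zero set of some $K\in G^s$ with $K\le0$. Solving $B_{tt}=-KB$ with $B(0,x)=1$ and $B_t(0,x)=0$ gives a complete metric $dt^2+B^2dx^2$ of curvature $K$, to which the theorem applies. To our knowledge, (a) is new when $K$ has general zeros of infinite order, and (b) is new even for real analytic metrics.
\end{remark}

\begin{remark}\label{smoothcase}
By Hilbert's theorem on the hyperbolic plane, the compact set in (b) cannot be replaced by $\Sigma$. We make no claim for general $C^\infty$ metrics with $K\le0$. However, for $C^\infty$ metrics with $K<0$ we prove (b) with a $C^\infty$ embedding, so Poznyak's discs can be embedded too.
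\end{remark}

The proof rolls the disc into a thin scroll. The linearized equations then resemble a wave equation with speed $\sqrt\kappa$, where $\kappa$ is a positive multiple of $-K$. If $\kappa$ is replaced by $\kappa+\delta$, the growth of a wave is controlled by the total variation of $\log(\kappa+\delta)$ along the paths it can follow. We must therefore count how often $\kappa$ can pass through its dyadic levels.

We take the method of counting from Jesurum's work~\cite{Jesurum} on Fourier restriction to curves with vanishing torsion, which builds on~\cite{CFW,Sjolin}. There, the set where the torsion has size $\delta$ is cut into intervals so short that the curve can be replaced by a Taylor polynomial. On each interval one uses an estimate that is uniform over polynomials of bounded degree. The number of intervals is a small power of $1/\delta$, and slight extra damping absorbs it. Here $\kappa$ takes the place of the torsion, and Gevrey regularity takes the place of the damping. One new difficulty is that our paths are only Lipschitz, so $\kappa$ is not smooth along them. The count survives nonetheless.

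\begin{theorem}\label{count}
Let $N\ge2$ be an integer, let $A\ge1$, and let $\kappa\ge0$ be a smooth function on $[0,T]\times\R$ with
\[
|\partial_t\kappa|+|\partial_t^N\kappa|\le A,\qquad |\partial_y\kappa|\le A\sqrt\kappa .
\]
If $0<\delta\le1$ and $y\colon[0,T]\to\R$ is Lipschitz with $|y'(t)|\le A\sqrt{\kappa(t,y(t))+\delta}$ almost everywhere, then
\[
\int_0^T\Big|\frac{d}{dt}\log\big(\kappa(t,y(t))+\delta\big)\Big|\,dt
\le C_{N,A}(1+T)\,\delta^{-1/N}\log\frac2\delta .
\]
\end{theorem}

\subsection*{History}
The local embedding problem goes back to Schl\"afli in 1873. It was solved by Janet and Cartan for analytic metrics, and it is classical when $K\ne0$; see~\cite{HanHong}. Lin~\cite{Lin1,Lin2} constructed embeddings of any finite smoothness when $K\ge0$, and when $K$ vanishes with nonzero gradient. The result closest to Theorem~\ref{main}(a) is due to Han, Hong, and Lin~\cite{HHL}. They treated smooth metrics with $K\le0$ under a nondegeneracy assumption on $\nabla K$. Han and Khuri~\cite{HanKhuri} handled certain changes of sign of finite order.

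Some hypothesis beyond smoothness is needed. A recent preprint~\cite{OpenAI} constructs a smooth metric, Euclidean to infinite order at a point, with no smooth isometric immersion near that point. A smooth counterexample with $K\le0$ had been announced in~\cite{NY}, although later papers such as~\cite{HanKhuri} continued to list the existence of smooth counterexamples as open. We do not use either construction.

In the large, Efimov extended Hilbert's theorem to all complete surfaces with $K\le-1$; see~\cite{HanHong}. Poznyak's theorem shows that there is no obstruction on bounded discs when $K<0$, and Hong~\cite{Hong} immersed complete surfaces whose negative curvature decays suitably. For recent work on $W^{2,p}$ immersions of negatively curved metrics, see~\cite{Li}. Our use of a small parameter and of Riemann invariants comes from the method of Rozhdestvenskii and Poznyak described in~\cite{Poznyak}.

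The linear model is $z_{tt}=(\kappa z_x)_x$. For smooth $\kappa=\kappa(t)\ge0$, Colombini and Spagnolo~\cite{CS} showed that the Cauchy problem can be ill-posed in $C^\infty$. Colombini, Jannelli, and Spagnolo~\cite{CJS} proved that it is nevertheless well-posed in every Gevrey class. We borrow their regularized energies, and for constant paths Theorem~\ref{count} follows from their main lemma. For special coefficients depending on both variables, see Colombini and Nishitani~\cite{CN}. Estimating derivatives of all orders at once is also a standard device in this subject; see, for example,~\cite{DAncona}.

\subsection*{Outline of proof}
Section~\ref{geometry} writes the Gauss--Codazzi equations as a system with a small parameter and shows that suitable solutions give embedded surfaces. This reduces Theorem~\ref{main} to an existence statement, Theorem~\ref{exist}. Section~\ref{decomposition} proves Theorem~\ref{count} by following the roots of Taylor polynomials on short intervals. Section~\ref{energy} turns Theorem~\ref{count} into estimates for the nonlinear system and proves Theorem~\ref{exist}.

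\subsection*{Notation}
The exponent $s>1$ is fixed. Constants $C$ may depend on $s$, $T$, and the coefficients and initial data of the problem, but never on $\eps$, $n$, or an order of differentiation. We write $\|f\|_J=\sup_J|f|$ and $j_+=\max(j,0)$. The symbol $\T$ denotes a circle of any length, and functions on $\T$ are identified with periodic functions on $\R$. We use freely that $G^s$ contains cutoff functions and is stable under composition, taking inverse maps, and solving ordinary differential equations with parameters~\cite{Komatsu1,Komatsu2}.

\section{Proof of Theorem~\ref{main}}\label{geometry}

We work in Fermi coordinates along a geodesic. Thus, near the square $\Omega=[-T,T]^2$,
\begin{equation}\label{fermi}
g=dt^2+B(t,x)^2dx^2,\qquad B>0,\quad B(0,x)=1,\quad B_t(0,x)=0 .
\end{equation}
Put
\[
\alpha=BB_t,\qquad \beta=B_t/B,\qquad \gamma=B_x/B,\qquad \kappa=-KB^2\ge0 .
\]
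The Gauss--Codazzi equations for $h=h_{11}dt^2+2h_{12}dt\,dx+h_{22}dx^2$ are
\begin{equation}\label{GC}
\begin{aligned}
h_{11}h_{22}-h_{12}^2&=-\kappa,\\
\partial_th_{22}-\partial_xh_{12}&=\beta h_{22}-\gamma h_{12}+\alpha h_{11},\\
\partial_th_{12}-\partial_xh_{11}&=-\beta h_{12}.
\end{aligned}
\end{equation}
For $0<\eps\le1$, let $a=\eps^2\kappa$. We seek a solution of the form
\begin{equation}\label{ansatz}
h_{11}=\frac{u^2-av^2}{\eps v},\qquad h_{12}=-\frac{u}{\eps v},\qquad h_{22}=\frac1{\eps v},\qquad v>0 .
\end{equation}
The first equation in~\eqref{GC} then holds identically. Write
\[
D=\partial_t+u\partial_x,\qquad \Phi=\beta+\gamma u+\alpha(u^2-av^2).
\]
The other two equations become
\[
(1/v)_t+(u/v)_x=\Phi/v,\qquad (u/v)_t+(u^2/v)_x-(av)_x=-\beta u/v,
\]
or equivalently
\begin{equation}\label{system}
Du=v(av)_x-(\beta+\Phi)u,\qquad Dv=vu_x-\Phi v .
\end{equation}

\begin{proposition}\label{scroll}
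Let $\lambda>\max_\Omega|\gamma|$. Suppose that for all small $\eps$ the system~\eqref{system} has a smooth solution on $\Omega$ such that
\begin{equation}\label{hyp}
u(0,\cdot)=0,\qquad |u|\le C\eps^2,\qquad (u,v)\to(0,e^{\lambda x}/B)\text{ in }C^1(\Omega)\text{ as }\eps\to0 .
\end{equation}
Then for small $\eps$ there is a smooth isometric immersion $X$ of $((-T,T)^2,g)$ in $\R^3$ that is injective on $[-T/2,T/2]^2$. If $B,u,v\in G^s$, then $X\in G^s$.
\end{proposition}

\begin{proof}
For small $\eps$, the function $v$ is bounded below by a positive constant, so~\eqref{ansatz} solves~\eqref{GC} and
\begin{equation}\label{sizes}
|h_{11}|+|h_{12}|\le C\eps,\qquad |h_{22}|\le C/\eps .
\end{equation}
Bonnet's theorem gives an isometric immersion $X$ with second fundamental form $h$. The frame consisting of $\f_1=X_t$, $\f_2=X_x/B$, and the unit normal $\f_3$ satisfies
\begin{equation}\label{frame}
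\begin{aligned}
\partial_t\f_1&=h_{11}\f_3, & \partial_x\f_1&=B_t\f_2+h_{12}\f_3,\\
\partial_t\f_2&=B^{-1}h_{12}\f_3, & \partial_x\f_2&=-B_t\f_1+B^{-1}h_{22}\f_3,\\
\partial_t\f_3&=-h_{11}\f_1-B^{-1}h_{12}\f_2,\quad & \partial_x\f_3&=-h_{12}\f_1-B^{-1}h_{22}\f_2 .
\end{aligned}
\end{equation}
Integrating first along $t=0$ and then in $t$ shows that $X\in G^s$ when the coefficients are in $G^s$. To prove injectivity, we show that the sections of the surface by a family of parallel planes are spirals.

On $t=0$ we have $B_t=h_{12}=0$, so $\f_1(0,x)$ is a constant unit vector $\mathbf e$. By~\eqref{sizes}, $|\f_1-\mathbf e|\le C\eps$ everywhere. Set $p_i=\mathbf e\cdot\f_i$. Then $|p_2|+|p_3|\le C\eps$. When we pair~\eqref{frame} with $\mathbf e$, the large coefficient $h_{22}$ multiplies only $p_2$ or $p_3$. Hence $p_2$ and $p_3$ are bounded in $C^1$. It follows that, as $\eps\to0$,
\begin{equation}\label{limits}
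p_2^2,\ p_3^2,\ up_2\to0\quad\text{and}\quad p_1=(1-p_2^2-p_3^2)^{1/2}\to1\quad\text{in }C^1 .
\end{equation}

The height $z=\mathbf e\cdot X$ satisfies $z_t=p_1$ and $z_x=Bp_2$. It is constant on $t=0$, and after a translation it vanishes there. Take $\eps$ so small that $p_1\ge2/3$. On $[-T/2,T/2]^2$ we have $|z|\le T/2$. For $|z_0|\le T/2$, the level set $\{z=z_0\}$ is a graph $t=\theta(x)$ over all of $(-T,T)$, with
\[
|\theta|\le3T/4,\qquad |\theta'|=|Bp_2/p_1|\le C\eps .
\]
It therefore suffices to show that each plane curve $\Gamma(x)=X(\theta(x),x)$ is injective.

The unit tangent of $\Gamma$ and its unit normal within the plane are
\[
\mathbf t=\frac{p_1\f_2-p_2\f_1}{\sqrt{1-p_3^2}},\qquad
\mathbf n=\frac{\f_3-p_3\mathbf e}{\sqrt{1-p_3^2}} .
\]
Its signed curvature $k_\Gamma$ satisfies $k_\Gamma\,\mathbf n\cdot\f_3=h(\mathbf t,\mathbf t)$. By~\eqref{ansatz}, this gives $\eps k_\Gamma(x)=\Psi_\eps(\theta(x),x)$, where
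\[
\Psi_\eps=\frac{(p_1/B+up_2)^2-av^2p_2^2}{v\,(1-p_3^2)^{3/2}} .
\]
By~\eqref{hyp} and~\eqref{limits}, $\Psi_\eps\to e^{-\lambda x}/B$ in $C^1$. The limit is positive on $\Omega$, and its $x$-derivative $-(\lambda+\gamma)e^{-\lambda x}/B$ is negative there. Since $|\theta'|\le C\eps$, we have $k_\Gamma>0$ and $k_\Gamma'<0$ for all $|z_0|\le T/2$ once $\eps$ is small.

We finish with the Tait--Kneser argument (see~\cite{GTT}). Let $r=1/k_\Gamma$ and $Z=\Gamma+r\mathbf n$, so that $Z'=r'\mathbf n$. Since $r'>0$ and $\mathbf n$ is not constant on any interval,
\[
|Z(x_2)-Z(x_1)|<r(x_2)-r(x_1)\qquad\text{for }x_1<x_2 .
\]
If $\Gamma(x_1)=\Gamma(x_2)$, the left side equals $|r(x_2)\mathbf n(x_2)-r(x_1)\mathbf n(x_1)|$, which is at least the right side. This is a contradiction.
\end{proof}

The required solutions are supplied by the next theorem, whose proof occupies the rest of the paper. In it, the coefficients need not come from a metric.

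\begin{theorem}\label{exist}
Let $\alpha,\beta,\gamma,\kappa\in G^s([-T,T]\times\T)$ with $\kappa\ge0$, and let $v^0\in G^s(\T)$ be positive. Set
\[
\bar v(t,x)=v^0(x)\exp\Big(-\int_0^t\beta(\tau,x)\,d\tau\Big).
\]
For all small $\eps$, the system~\eqref{system} with $a=\eps^2\kappa$ has a $G^s$ solution on $[-T,T]\times\T$ with $(u,v)=(0,v^0)$ at $t=0$. Moreover, $|u|\le C\eps^2$, and $(u,v)\to(0,\bar v)$ in $C^1$ as $\eps\to0$.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{main}]
For (a), take Fermi coordinates centered at the given point, and take $T$ small. For (b), the normal exponential map of a complete geodesic is a diffeomorphism from $\R^2$ onto $\Sigma$, because $\Sigma$ is a Cartan--Hadamard surface. Take $T$ so large that the compact set lies in $(-T/2,T/2)^2$. In both cases~\eqref{fermi} holds near $\Omega$ with $B\in G^s$.

Fix $\lambda>\max_\Omega|\gamma|$. Choose a $G^s$ cutoff $0\le\chi(x)\le1$ that equals $1$ on $[-T,T]$ and is supported in a slightly larger interval. Replace $\alpha,\beta,\gamma,\kappa$ by $\chi\alpha$, $\chi\beta$, $\chi\gamma$, $\chi\kappa+1-\chi$, and let $v^0=\exp(\lambda x\chi(x))$. Extend all five functions periodically in $x$ with a large period.

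On $\Omega$ the coefficients are unchanged and $\bar v=e^{\lambda x}/B$. Theorem~\ref{exist} therefore gives~\eqref{hyp}. By Proposition~\ref{scroll}, the compact square $[-T/2,T/2]^2$ has an injective isometric immersion of class $G^s$, and this is an embedding.
\end{proof}

\section{The Decomposition}\label{decomposition}

In this section we prove Theorem~\ref{count}. Put $b=\kappa+\delta$, $f(t)=b(t,y(t))$, and $m=N-1$. The hypotheses give $|\partial_y\sqrt b|\le A$ and, almost everywhere,
\begin{equation}\label{chain}
\frac{|f'(t)|}{f(t)}\le\psi(t)+A^2,\qquad\text{where }\psi(t)=\frac{|b_t(t,y(t))|}{f(t)}\le\frac A\delta .
\end{equation}
Our task is to bound the integral of $\psi$.

\subsection*{Polynomial approximation}
For each $t$, freeze the second variable at $y(t)$ and form the Taylor polynomial
\[
P_t(z)=\sum_{j=0}^m\partial_t^jb(t,y(t))\frac{(z-t)^j}{j!}.
\]

\begin{lemma}\label{taylor}
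For each $0<\eta\le1/2$ there is $c_0=c_0(\eta,N,A)>0$ with the following property. If $J\subset[0,T]$ is a compact interval of length at most $c_0\delta^{1/N}$, then
\[
\|P_t-P_{t_0}\|_J\le4\eta\|P_{t_0}\|_J\qquad\text{for all }t,t_0\in J .
\]
\end{lemma}

\begin{proof}
Choose $c_0$ with $3A^2c_0+Ac_0^N\le\eta$, and let $H=\|f\|_J\ge\delta$. For $t,\tau\in J$ we have $|y(t)-y(\tau)|\le Ac_0\sqrt H$, so
\[
\big|\sqrt{b(\tau,y(t))}-\sqrt{f(\tau)}\big|\le A^2c_0\sqrt H\le\sqrt H .
\]
Thus $|b(\tau,y(t))-f(\tau)|\le3A^2c_0H$. By Taylor's theorem,
\[
|b(\tau,y(t))-P_t(\tau)|\le A|J|^N\le Ac_0^NH .
\]
Hence $\|P_t-f\|_J\le\eta H$ for every $t\in J$. This gives both $\|P_t-P_{t_0}\|_J\le2\eta H$ and $\|P_{t_0}\|_J\ge H/2$.
\end{proof}

\begin{lemma}\label{roots}
There is $\eta=\eta(m)\in(0,1/2]$ with the following property. Let $p\ne0$ and $q$ be polynomials of degree at most $m$ with $\|p-q\|_{[0,1]}\le4\eta\|p\|_{[0,1]}$. Then every complex zero $z$ of $q$ with $|z|\le1$ lies within $1/(8m)$ of a zero of $p$.
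\end{lemma}

\begin{proof}
Otherwise, for each zero $\zeta$ of $p$ and each $\tau\in[0,1]$,
\[
|\tau-\zeta|\le2+|z-\zeta|\le(1+16m)|z-\zeta| .
\]
Multiplying over the zeros gives $\|p\|_{[0,1]}\le(1+16m)^m|p(z)|$. On the other hand, by equivalence of norms on polynomials of degree at most $m$,
\[
|p(z)|=|(p-q)(z)|\le C_m\eta\|p\|_{[0,1]} .
\]
These inequalities are incompatible if $\eta$ is small.
\end{proof}

We fix this $\eta$ and the corresponding $c_0$.

\subsection*{The motion of the roots}
Since $P_t(t)=f(t)>0$, we can write
\begin{equation}\label{factor}
P_t(t+z)=f(t)\prod_{i=1}^m\big(1-\omega_i(t)z\big),\qquad\omega_i(t)\in\mathbb C .
\end{equation}
The $\omega_i(t)$ are the roots of the monic polynomial $\omega^mP_t(t+1/\omega)/f(t)$, whose coefficients are continuous in $t$. They can therefore be labeled so that each is a continuous function on $[0,T]$; see~\cite[Theorem II.5.2]{Kato}. Comparing linear terms in~\eqref{factor} gives
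\begin{equation}\label{sumroots}
\psi(t)\le\sum_{i=1}^m|\omega_i(t)| .
\end{equation}
The next lemma says that a root of $P_t$ moves too slowly to keep up with $t$.

\begin{lemma}\label{slow}
If $0<t_1-t_0\le c_0\delta^{1/N}$, then for each $i$,
\[
\min\big(|\omega_i(t_0)|,|\omega_i(t_1)|\big)<\frac4{t_1-t_0} .
\]
\end{lemma}

\begin{proof}
Suppose not, and let $\ell=t_1-t_0$. The formula
\[
\zeta(t)=\frac{t-t_0+1/\omega_i(t)}{\ell},\qquad t_0\le t\le t_1,
\]
defines a continuous path in the Riemann sphere. When $\zeta(t)$ is finite, it is a zero of $q_t(z)=P_t(t_0+\ell z)$. We have $|\zeta(t_0)|\le1/4$ and $|\zeta(t_1)-1|\le1/4$, so $|\zeta|$ takes every value in $[1/4,3/4]$.

By Lemmas~\ref{taylor} and~\ref{roots}, each of these values lies within $1/(8m)$ of the modulus of a zero of $q_{t_0}$. Thus $[1/4,3/4]$ is covered by at most $m$ intervals of length $1/(4m)$, which is impossible.
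\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
Divide $[0,T]$ into at most $1+Tc_0^{-1}\delta^{-1/N}$ intervals $I$ of length at most $c_0\delta^{1/N}$. By Lemma~\ref{slow}, the set $\{t\in I:|\omega_i(t)|\ge\rho\}$ has diameter at most $4/\rho$ for each $\rho>0$. With~\eqref{sumroots}, this gives
\[
|\{t\in I:\psi(t)>\rho\}|\le4m^2/\rho .
\]
Since $\psi\le A/\delta$, we obtain
\[
\int_I\psi\,dt\le|I|+\int_1^{A/\delta}\frac{4m^2}{\rho}\,d\rho=|I|+4m^2\log\frac A\delta .
\]
Now sum over $I$ and use~\eqref{chain}.
\end{proof}

\section{The Energy Inequality}\label{energy}

It remains to prove Theorem~\ref{exist}. The system keeps its form when $t,u,\alpha,\beta$ all change sign, so we estimate only for $t\ge0$. In this section, an integer subscript on $u$, $v$, or a coefficient denotes that number of $x$-derivatives. Fix an integer $N\ge8s$, and put
\[
\delta_k=k^{-2s},\qquad c_k=\eps\sqrt{\kappa+\delta_k},\qquad \ell_k=\log(\kappa+\delta_k).
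\]
For $n\ge N+2$, let $(S_n)$ denote the system~\eqref{system} with $a=c_n^2$ and initial data $(0,v^0)$.

Since $\kappa\ge0$, Glaeser's inequality~\cite{Glaeser} gives $\kappa_x^2\le2\kappa\sup|\kappa_{xx}|$. In particular,
\begin{equation}\label{levi}
|a|+|a_x|\le Cc_n\le Cc_k\le C\qquad(1\le k\le n).
\end{equation}
Choose $M\ge1+\max_{j\le N}\sup|\partial_x^j\bar v|$ so that $M$ also bounds $\alpha,\beta,\gamma,a$ and their first two $x$-derivatives, for all $n$ and all $\eps\le1$. The main estimate is the following.

\begin{proposition}\label{apriori}
There are $\eps_0>0$ and $C$, independent of $n$ and of $T'\le T$, with the following property. Let $\eps\le\eps_0$, and let $(u,v)$ be a smooth solution of $(S_n)$ on $[0,T']\times\T$ such that
\begin{equation}\label{low}
|u_j|,\ |v_j|\le M\qquad(0\le j\le N).
\end{equation}
Then $|u_j|+|v_j|\le C^{j+1}j!^s$ for $0\le j\le n-1$.
\end{proposition}

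\begin{proof}[Deduction of Theorem~\ref{exist}]
Multiplying the second equation of $(S_n)$ by $a>0$ makes the system symmetric hyperbolic. It therefore has a smooth local solution, which continues as long as $u,v,u_x,v_x$ remain bounded~\cite[Chapter 16]{Taylor}. Consider an interval $[0,T']$ on which the solution exists and
\begin{equation}\label{boot}
\|(u,v-\bar v)(t,\cdot)\|_{C^N(\T)}\le1 .
\end{equation}
Then~\eqref{low} holds, so Proposition~\ref{apriori} bounds $(u,v)$ in $C^{N+1}(\T)$.

The first equation gives $|Du|\le C|u|+C\eps^2$, and hence $|u|\le C\eps^2$. Interpolating with $|u_2|\le M$ gives $|u_1|\le C\eps$. The second equation now reads
\[
\partial_t(v-\bar v)=-\beta(v-\bar v)+O(\eps),
\]
so $|v-\bar v|\le C\eps$. By interpolation with the $C^{N+1}$ bound, the left side of~\eqref{boot} is at most $C\eps^{1/(N+1)}$. This is at most $1/2$ when $\eps$ is below a threshold independent of $n$ and $T'$. By continuity, the solution exists on $[0,T]$ and satisfies all these bounds there. The same holds on $[-T,0]$.

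Fix such an $\eps$ and let $n\to\infty$. Each $x$-derivative of the solution stays bounded by Proposition~\ref{apriori}, and then each mixed derivative stays bounded by the equations. A subsequence converges in $C^\infty$ to a solution with $a=\eps^2\kappa$. The limit satisfies $|u|\le C\eps^2$. It is within $C\eps^{1/(N+1)}$ of $(0,\bar v)$ in $C^1$, where the time derivatives are estimated from the equations. It also satisfies $|u_j|+|v_j|\le C^{j+1}j!^s$ for all $j$.

Finally, we check Gevrey regularity in both variables. Repeated use of the equations expresses a derivative of $(u,v)$ of order $m$ as a sum of products of derivatives of the coefficients and $x$-derivatives of $u$ and $v$. The orders $j_1,\dots,j_p$ in each product add up to at most $m$, so
\[
(j_1!\cdots j_p!)^s\le m!^{s-1}j_1!\cdots j_p! .
\]
The sum is therefore at most $m!^{s-1}$ times the sum obtained by making all signs positive and replacing each factor of order $j$ by $C^{j+1}j!$. The latter sum is at most $C^{m+1}m!$, by the majorant proof of the Cauchy--Kovalevskaya theorem. Thus $u,v\in G^s$.
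\end{proof}

\subsection*{Proof of Proposition~\ref{apriori}}
Fix a solution satisfying~\eqref{low}. We first construct weights from Theorem~\ref{count}, then prove a product estimate, and finally integrate along characteristics.

Call a Lipschitz path $\xi$ \textbf{admissible} if
\[
|\xi'(\tau)-u(\tau,\xi(\tau))|\le Mc_n(\tau,\xi(\tau))
\]
almost everywhere. For $1\le k\le n$, define
\[
w_k(t,x)=\sup_\xi\int_0^t\Big|\frac{d}{d\tau}\ell_k(\tau,\xi(\tau))\Big|\,d\tau,
\]
where the supremum is over admissible paths on $[0,t]$ with $\xi(t)=x$. We will not need any regularity of $w_k$.

\begin{lemma}\label{weights}
We have $0\le w_k\le C\sqrt k$, and $w_k\le w_{k+1}\le w_k+C$ for $k<n$. Along every admissible path, for $\tau\le t$,
\begin{equation}\label{dpp}
w_k(t,\xi(t))-w_k(\tau,\xi(\tau))\ge\int_\tau^t\Big|\frac{d}{d\sigma}\ell_k(\sigma,\xi(\sigma))\Big|\,d\sigma .
\end{equation}
\end{lemma}

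\begin{proof}
Let $Y$ be the flow defined by $Y_t=u(t,Y)$ and $Y(0,y)=y$. By~\eqref{low}, $e^{-MT}\le Y_y\le e^{MT}$. Put $\tilde\kappa(t,y)=\kappa(t,Y(t,y))$. Glaeser's inequality gives $|\tilde\kappa_y|\le C\sqrt{\tilde\kappa}$.

We have $\partial_t^j\tilde\kappa=(D^j\kappa)(t,Y)$. Here $D^j\kappa$ is a polynomial in derivatives of $\kappa$ and derivatives of $u$ of order less than $j$. The equations express the latter through derivatives of the coefficients and $x$-derivatives of $u,v$ of order less than $j$. Hence $|\partial_t^j\tilde\kappa|\le C$ for $j\le N$.

If $\xi(t)=Y(t,y(t))$ is admissible, then $Y_yy'=\xi'-u$, so $|y'|\le C\sqrt{\tilde\kappa+\delta_k}$ for every $k\le n$. Theorem~\ref{count} now gives
\[
w_k\le Ck^{2s/N}\log(2k^{2s})\le C\sqrt k .
\]
Passing from $k$ to $k+1$ multiplies the integrand defining $w_k$ by $(\kappa+\delta_k)/(\kappa+\delta_{k+1})$, which lies between $1$ and $1+C/k$. Thus $0\le w_{k+1}-w_k\le Cw_k/k\le C$. Finally, \eqref{dpp} follows by concatenating admissible paths.
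\end{proof}

For $k\ge4$ we have $k-3\ge k/4$. The Gevrey bounds therefore allow us to choose $R_0\ge1$, independent of $n$ and $\eps$, such that
\begin{equation}\label{R0}
\sqrt{1+\max\kappa}\ \big(|f_{k-1}|+|f_k|+|f_{k+1}|\big)\le\tfrac14(k-1)!^sR_0^{k-3}\qquad(4\le k\le n)
\end{equation}
for each $f\in\{\alpha,\beta,\gamma,a,v^0\}$. Let $R(t)=R_0e^{\Lambda t}$, where $\Lambda>0$ will be chosen later, and assume that
\[
\eps\le\eps_0:=1/R(T).
\]
Until $\Lambda$ is chosen, no constant depends on it. Define the majorants
\[
F_j=Mj!^sR^{(j-2)_+}e^{w_{j+1}}\quad(0\le j\le n-1),\qquad E_k=kF_{k-1}\quad(4\le k\le n).
\]

\begin{lemma}\label{product}
Let $2\le p\le5$, $3\le l\le n-1$, and $d\in\{0,1,2\}$. Then
\[
\sum_{\substack{j_1+\dots+j_p=l+d\\ 0\le j_i\le l}}\frac{(l+d)!}{j_1!\cdots j_p!}F_{j_1}\cdots F_{j_p}\le Cl^dF_l .
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $j_1$ is the largest index. Put $r=j_2+\dots+j_p$, so that $r\ge d$ and $j_1\ge r/4$.

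The total power of $R$ is $\sum_i(j_i-2)_+\le l-2$. Indeed, this is clear if at most one index exceeds $2$, and otherwise the sum is at most $l+d-4$. By Lemma~\ref{weights},
\[
\sum_iw_{j_i+1}\le w_{l+1}+C\sqrt{r+1}.
\]
Since $l=j_1+(r-d)$, we have $\binom l{j_1}\ge2^{\min(j_1,r-d)}\ge2^{r/4-2}$. Hence
\[
j_1!\cdots j_p!\le j_1!\,r!\le(r+1)^2j_1!\,(r-d)!\le4(r+1)^22^{-r/4}\,l! .
\]
Also $(l+d)!\le Cl^d\,l!$, and at most $(r+1)^3$ tuples have a given value of $r$. The sum is thus bounded by
\[
Cl^dF_l\sum_{r\ge0}(r+1)^{2s+1}2^{-(s-1)r/4}e^{C\sqrt{r+1}},
\]
and this series converges because $s>1$.
\end{proof}

For $4\le k\le n$, define the energy
\[
U_k=\max\big(|u_k|+c_k|v_k|,\ k|v_{k-1}|\big).
\]
By~\eqref{R0}, $U_k\le E_k/4$ at $t=0$.

\begin{lemma}\label{improve}
There is a choice of $\Lambda$, independent of $n$, $\eps$, and $T'$, for which the following holds. If $U_k\le E_k$ on $[0,t_*]\times\T$ for all $4\le k\le n$, then $U_k\le\frac34E_k$ there for all such $k$.
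\end{lemma}

\begin{proof}
We have $jF_{j-1}\le F_j$. The hypothesis, \eqref{low}, and~\eqref{R0} therefore give
\begin{equation}\label{all}
|f_j|\le F_j\qquad\text{for }0\le j\le n-1\text{ and }f\in\{u,v,\alpha,\beta,\gamma,a\}.
\end{equation}
Apart from $u_t$ and $v_t$, every term of~\eqref{system} expands into products of between two and five of these functions, with at most one $x$-derivative in each product. Fix $4\le k\le n$. We claim that
\begin{equation}\label{diff}
Du_k=c_n^2vv_{k+1}+r_1,\qquad Dv_k=vu_{k+1}+r_2,\qquad |r_1|+c_k|r_2|\le CkE_k .
\end{equation}
To see this, apply $\partial_x^k$ to~\eqref{system}. The terms containing $u_{k+1}$ or $v_{k+1}$ are those displayed or included in $D$. The remaining terms are of three kinds.
\begin{enumerate}
\item Every factor has order at most $k-1$. By~\eqref{all} and Lemma~\ref{product} with $l=k-1$ and $d\in\{1,2\}$, these terms add up to at most $Ck^2F_{k-1}=CkE_k$.
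\item One of $\alpha,\beta,\gamma,a$ has order $k$ or $k+1$. The other factors then have order at most one. By~\eqref{R0}, these terms add up to at most $CkF_{k-1}$.
\item One factor is $u_k$ or $v_k$. Its total coefficient is $O(k)$ by~\eqref{low}. This suffices for $u_k$ in both equations, and for $v_k$ in $c_kr_2$. In $r_1$, the total coefficient of $v_k$ is
\[
k(av)_x+av_x+2a_xv+2\alpha auv,
\]
which is $O(kc_k)$ by~\eqref{levi}.
\end{enumerate}
This proves~\eqref{diff}. Next apply $\partial_x^{k-1}$ to the second equation. Outside $Dv_{k-1}$, the only term with a factor of order $k$ is $vu_k$. Lemma~\ref{product} with $l=k-1$ and $d\in\{0,1\}$ bounds the rest by $CkF_{k-1}$, so
\begin{equation}\label{third}
|D(kv_{k-1})|\le CkE_k .
\end{equation}

Now set $\phi_\pm=u_k\pm c_kv_k$ and $D_\pm=D\mp vc_n\partial_x$. From~\eqref{diff},
\[
D_\pm\phi_\pm=\pm v(c_k-c_n)(u_{k+1}\mp c_nv_{k+1})+r_1\pm c_kr_2\pm\tfrac12(D_\pm\ell_k)\,c_kv_k .
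\]
The first term vanishes when $k=n$. When $k<n$, we have $0\le c_k-c_n\le\eps k^{-s}$ and, by Lemma~\ref{weights},
\[
|u_{k+1}|+c_n|v_{k+1}|\le E_{k+1}\le Ck^sRE_k .
\]
Since $\eps R\le1$, the first term is at most $CE_k$. Therefore
\begin{equation}\label{riemann}
|D_\pm\phi_\pm|\le\big(Ck+\tfrac12|D_\pm\ell_k|\big)E_k .
\end{equation}
Let $C_1$ be a constant for which both~\eqref{third} and~\eqref{riemann} hold, and choose $\Lambda=8C_1$. Then $C_1k\le\frac12\Lambda(k-3)$ for $k\ge4$.

Let $\phi$ be one of $\phi_+$, $\phi_-$, $kv_{k-1}$. Follow the integral curve of $D_+$, $D_-$, or $D$, respectively, from time $0$ to a given point $(t,x)$ with $t\le t_*$. This curve is admissible because $|v|\le M$. Regard all quantities as functions of time along it, and put $\mu=\Lambda(k-3)+|\ell_k'|$. By~\eqref{third}, \eqref{riemann}, and~\eqref{dpp},
\[
|\phi'(\tau)|\le\tfrac12\mu(\tau)E_k(\tau)\le\tfrac12E_k(t)\,\mu(\tau)\exp\Big(-\int_\tau^t\mu\Big).
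\]
Integrating gives
\[
|\phi(t)|\le\tfrac14E_k(0)+\tfrac12E_k(t)\le\tfrac34E_k(t).
\]
Since $U_k=\max(|\phi_+|,|\phi_-|,k|v_{k-1}|)$, the lemma follows.
\end{proof}

We can now finish the proof of Proposition~\ref{apriori}. The finitely many functions $U_k$ are uniformly continuous on $[0,T']\times\T$. Hence there is $\tau_0>0$, depending on the solution, such that each changes by at most $1/4$ in time $\tau_0$ along an integral curve of $D$. Along these curves $E_k$ is nondecreasing and at least $1$. Thus the bounds $U_k\le\frac34E_k$ up to time $t_*$ imply $U_k\le E_k$ up to time $\min(t_*+\tau_0,T')$, and Lemma~\ref{improve} then restores the factor $\frac34$.

Starting from $t_*=0$, we reach $T'$ in finitely many steps. So~\eqref{all} holds on $[0,T']\times\T$, and
\[
|u_j|+|v_j|\le2Mj!^sR(T)^je^{C\sqrt{j+1}}\le C^{j+1}j!^s\qquad(0\le j\le n-1).
\]
This proves Proposition~\ref{apriori}, and with it Theorem~\ref{main}. \qed

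\begin{proof}[Proof of the last assertion of Remark~\ref{smoothcase}]
If $g$ is smooth and $K<0$, then the periodic extension of $\kappa$ in Section~\ref{geometry} is smooth and positive. Take $s=2$, and fix $n\ge N+2$ with $\delta_n\le\min\kappa$. The system~\eqref{system} with $a=\eps^2\kappa$ is exactly $(S_n)$ for the nonnegative function $\kappa-\delta_n$.

For this one value of $n$, the proof of Proposition~\ref{apriori} uses only finitely many derivatives of the data, so Gevrey regularity is not needed. The continuation argument based on~\eqref{boot} gives smooth solutions satisfying~\eqref{hyp}, and Proposition~\ref{scroll} gives the embedding.
\end{proof}

\end{document}
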